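# Minimum Spanning Acycles over Arbitrary Fields: Rates of Convergence and Gaussian Fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fraiman, Mukherjee, and Thoppe proved a law of large numbers, with real coefficients, for the empirical distribution of the weights in a random minimum spanning acycle (MSA). We show that the same limit holds over every field, with a polynomial rate and a sub-Gaussian deviation bound in the Kolmogorov metric. We then prove a functional central limit theorem with an explicit covariance. In particular, Janson's central limit theorem for the minimum spanning tree extends to all dimensions. As corollaries, the Linial–Peled acyclicity threshold does not depend on the field, and a conjecture of Łuczak and Peled on torsion holds at every fixed density below this threshold and fails at every fixed density above it.

## 1 Introduction

The MSA is the higher-dimensional version of the minimum spanning tree. Its face weights are the death times in the associated persistence diagram [25]. For the complete complex with uniform weights, Fraiman, Mukherjee, and Thoppe [7] found the limiting distribution of these weights. They left rates of convergence, deviation bounds, and central limit theorems as open problems.

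Their theorem also rests on spectral results that need characteristic zero, whereas persistence diagrams are usually computed over finite fields. We address the three problems and remove this restriction.

### 1.1 Overview of Key Contributions

Give independent uniform weights to the $d$-faces on $n$ vertices. The MSA has $r=\binom{n-1}{d}$ faces. Let $\mu_n$ be the empirical measure of their rescaled weights, and let $\mu$ be the limit found in [7].

**Theorem (informal summary).** *Over any field, $\mu_n$ converges to $\mu$ at a polynomial rate. It fluctuates around its mean on the scale $r^{-1/2}$. Away from one critical weight, the fluctuations converge to an explicit Gaussian process that does not depend on the field.*

Section 2 gives the precise statement. Section 4 shows that all but $o(r)$ faces of the MSA are common to all fields at once, and applies this to integral homology.

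### 1.2 Related Work

One line of work concerns MSA weights. For $d=1$, Frieze [8] found the limit $\zeta(3)$ of the total weight, and Janson [14] proved its asymptotic normality. For $d\ge2$, Hiraoka and Shirai [11] found the order of the total weight, Hino and Kanazawa [9] found the constant, and [7] found the empirical distribution. Mészáros [22] and Hino and Kanazawa [10] have since treated persistence diagrams of more general processes. These limit theorems for $d\geq2$ are laws of large numbers in characteristic zero. Central limit theorems are known for Euclidean MSAs [26] and for smooth spectral statistics of random complexes [16], but neither covers the present problem.

A second line concerns the Linial–Meshulam complex $Y(n,c/n)$. Linial and Peled [17] determined its real Betti numbers, its shadow, and its acyclicity threshold $c_*$. The problem over finite fields was left open in [18]; see also the recent discussion in [21]. Łuczak and Peled [19] conjectured that $H_{d-1}(Y(n,p);\mathbb Z)$ is torsion-free with high probability whenever $np$ is bounded away from $c_*$.

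### 1.3 Proof Outline

To find the mean, we add random unit vectors to the boundary matrix. This *pinning* device goes back to Montanari [23], and Coja-Oghlan et al. [6] used it to compute ranks over arbitrary fields. The usual pinning lemma concerns typical tuples of coordinates, and the facets of a simplex are not such a tuple. We prove a version for them using symmetry and positive association. This gives an approximate first-order equation for the mean corank. We solve it along an adaptive path, in the manner of Barbier and Macris [2].

Knowing the mean, we deduce that membership in the shadow is nearly determined by a local collapsing rule of the kind studied in [1, 17]. Gaussian limits then follow from a form of Chatterjee's resampling identity [5]; Cao [4] used this strategy on sparse graphs. Uniform bounds come from a variant of the inequality of Ivanisvili, van Handel, and Volberg [13].

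## 2 Main Result

Fix $d\ge1$, let $n\ge d+2$, and put $r=\binom{n-1}{d}$. There are $nr/(d+1)$ possible $d$-faces on $n$ vertices. A *facet* of a $d$-face is one of its $(d-1)$-faces. Over any field $\mathbb F$, the boundaries $\partial\sigma$ of the $d$-faces span a space of dimension $r$.

Give the $d$-faces independent weights $w_\sigma$, uniform on $[0,n]$. These are the weights of [7] multiplied by $n$. Let $Y_c=\{\sigma:w_\sigma\le c\}$. Together with the complete $(d-1)$-skeleton, this is a copy of $Y(n,c/n)$.

**Definition 1 (MSA).** The MSA $M_n$ is the set of $d$-faces of least total weight whose boundaries form a basis of this space.

**Definition 2 (Empirical measure).** Let $\mu_n=r^{-1}\sum_{\sigma\in M_n}\delta_{w_\sigma}$ and $\bar\mu_n=\mathbf E\mu_n$.

The greedy algorithm gives
$$
r\mu_n(c,\infty)=B(c):=r-\dim\operatorname{span}\{\partial\sigma:\sigma\in Y_c\}=\beta_{d-1}(Y_c;\mathbb F),
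$$
where the Betti number is reduced. Thus $\mu_n$ is also the empirical measure of the death times.

We next describe the limits. Let $\psi(t)=-\log t/(1-t)^d$. Let $t_*$ be the smallest root in $(0,1]$ of $(d+1)(1-t)+(1+dt)\log t=0$, and let $c_*=\lim_{t\uparrow t_*}\psi(t)$. For $c>c_*$, let $t(c)$ be the smallest root of $t=e^{-c(1-t)^d}$ in $(0,1]$. For $c\le c_*$, set $t(c)=1$. Put
$$
u(c)=1-t(c),\qquad s(c)=u(c)^{d+1},\qquad \mu(dc)=\frac{1-s(c)}{d+1}\,dc\quad(c\ge0).
$$
By [7], $\mu$ is a probability measure. Define a symmetric kernel by
$$
\Gamma(a,b)=\frac{a\,(1-s(b))}{d+1}+t(b)\bigl(1-t(a)+\log t(a)\bigr),\qquad 0\le a\le b. \tag{1}
$$
Finally, let $K(\rho,\rho')=\sup_c|\rho(c,\infty)-\rho'(c,\infty)|$ be the Kolmogorov metric, and let
$$
X_n(c)=\sqrt r\,(\mu_n-\bar\mu_n)(c,\infty).
$$

**Theorem 1 (Main Result).** *Let $\mathbb F$ be any field, possibly depending on $n$, and let $\gamma=\min\{1/4,\,1/(d+1)\}$.*

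*(i) There is a constant $C$, depending only on $d$, such that for all $x\ge0$,*
$$
K(\bar\mu_n,\mu)\le Cn^{-\gamma}\log^2n,\qquad \mathbf P\{K(\mu_n,\bar\mu_n)>Cr^{-1/2}+x\}\le e^{-rx^2/20}.
$$

*(ii) For each $\varepsilon>0$, the process $X_n$ converges in distribution, in the supremum norm on $D_\varepsilon=\{c\ge0:|c-c_*|\ge\varepsilon\}$, to a centered Gaussian process $X$ with covariance $\Gamma$.*

*(iii) Let $f(x)=f(0)+\nu([0,x))$, where $\nu$ is a locally finite signed measure with $\nu(\{c_*\})=0$ and $\int e^{-\alpha c}|\nu|(dc)<\infty$ for some $\alpha<1/2$. Then*
$$
\sqrt r\,(\mu_nf-\bar\mu_nf)\Rightarrow N\Bigl(0,\iint\Gamma(a,b)\,\nu(da)\,\nu(db)\Bigr),
$$
*and the variances converge.*

**Corollary 2.** *Let $W_n$ be the total weight of the MSA for weights uniform on $[0,1]$. Then $V_d=\iint_{[0,\infty)^2}\Gamma$ is positive and finite. Over any field,*
$$
\frac n{\sqrt r}(W_n-\mathbf EW_n)\Rightarrow N(0,V_d),\qquad \operatorname{Var}W_n\sim \frac{V_d}{d!}\,n^{d-2}.
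$$

For $d=1$, this is Janson's theorem [14].

**Remark 3.** Part (i) gives $\|K(\mu_n,\mu)\|_q=O(n^{-\gamma}\log^2n)$ for every $q\ge1$. The main theorem of [7] gives $o(1)$ for $\mathbb F=\mathbb R$. Its assertion about unbounded test functions follows from this by truncation, so it too holds over every field. The speed $r$ in (i) is optimal: with probability at least $e^{-r}$ no weight lies below $1$, and then $K(\mu_n,\mu)\ge1/(d+1)$.

**Remark 4.** For $d\ge2$, part (ii) cannot hold across $c_*$. Proposition 7 below gives $\Gamma(b,b)\ge b(1-s(b))^2/(d+1)$. Hence, as $a\uparrow c_*$ and $b\downarrow c_*$, the limiting variance of $X(b)-X(a)$ is at least $c_*s(c_*+)^2/(d+1)>0$. The jumps of $X_n$, however, have size $r^{-1/2}$.

## 3 Proofs

We first state four intermediate results and derive Theorem 1 from them. Their proofs follow. Constants $C$ never depend on $n$ or $\mathbb F$.

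Let $T_\sigma\le n$ be the first time $c$ at which $\partial\sigma$ is spanned by the boundaries of the faces in $Y_c\setminus\{\sigma\}$. Put $J_\sigma(c)=\mathbf 1[T_\sigma>c]$. Thus $J_\sigma(c)=0$ means that $\sigma$ lies in the *shadow* of $Y_c\setminus\{\sigma\}$. The variable $T_\sigma$ is independent of $w_\sigma$, and almost surely $\sigma\in M_n$ if and only if $w_\sigma<T_\sigma$. Writing $T$ for a variable with the common law of the $T_\sigma$, we get
$$
\bar\mu_n(c,\infty)=\frac{\mathbf E(T-c)_+}{d+1},\qquad \mathbf ET=d+1. \tag{2}
$$

**Proposition 5.** $K(\bar\mu_n,\mu)\le Cn^{-\gamma}\log^2n$.

**Proposition 6.** *For $c\ne c_*$, we have $\mathbf P\{T>c\}\to1-s(c)$. For each $\alpha<1$, we have $\mathbf P\{T>c\}\le C_\alpha e^{-\alpha c}$ for all $c\geq 0$ and all $n$.*

The next two statements involve resampling. Given a vector $w$ with independent coordinates, let $w'$ be an independent copy. Let $\xi_i$ be independent Bernoulli$(\theta)$ variables. Obtain $w^\xi$ from $w$ by substituting $w_i'$ wherever $\xi_i=1$.

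For a function $F$, let $\Delta_i^\xi F$ be its value at $w^\xi$ with coordinate $i$ set to $w_i$, minus its value with that coordinate set to $w_i'$. Write $\Delta_i$ when $\xi=0$. Write $J^\xi_\sigma$ and $Y_c^\xi$ for the objects computed from $w^\xi$. Then
$$
\Delta_\sigma^\xi B(c)=\epsilon_\sigma(c)J^\xi_\sigma(c),\qquad \epsilon_\sigma(c):=\mathbf 1[w_\sigma'\le c]-\mathbf 1[w_\sigma\le c]. \tag{3}
$$

**Proposition 7.** *Fix $\theta\in[0,1]$ and $0\le a\le b\le L$ with $a,b\ne c_*$. Let $\chi_\sigma=\chi(w_\sigma,w'_\sigma)$ satisfy $|\chi_\sigma|\le\mathbf 1[w_\sigma\wedge w'_\sigma\le L]$. Then*
$$
\frac1r\sum_\sigma\chi_\sigma J_\sigma(a)J^\xi_\sigma(b)-\frac{n\,\mathbf E\chi_\sigma}{d+1}\,\Pi_\theta(a,b)\to0\quad\text{in }L^2,
$$
*for constants satisfying $\Pi_0(a,a)=1-s(a)$, $\ \Pi_\theta(a,b)\ge(1-s(a))(1-s(b))$, and*
$$
\frac a{d+1}\int_0^1\Pi_\theta(a,b)\,d\theta=\Gamma(a,b). \tag{4}
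$$

**Lemma 8.** *For bounded scalar functions $F,G$ of $w$,*
$$
\operatorname{Cov}(G,F)=\frac12\int_0^1\sum_i\mathbf E\bigl[\Delta_iG\;\Delta_i^\xi F\bigr]\,d\theta. \tag{5}
$$
*For bounded vector-valued $F$, a seminorm $|\cdot|$, and $q\ge1$,*
$$
\bigl\|\,|F-\mathbf EF|\,\bigr\|_q\le\int_0^1\Bigl\|\,\Bigl|\sum_i(\theta-\xi_i)\Delta_iF\Bigr|\,\Bigr\|_q\,\frac{d\theta}{2\theta(1-\theta)}. \tag{6}
$$

**Proof of Theorem 1.** We begin with an oscillation bound. For a closed interval $I$ with left endpoint $a$, let $\operatorname{osc}_IF=\sup_{c\in I}|F(c)-F(a)|$. Let $A(I)$ count the faces $\sigma$ for which $\Delta_\sigma B$ is not constant on $I$. We claim that
$$
\|\operatorname{osc}_IX_n\|_q\le C\,\|A(I)/r\|_{q/2}^{1/2},\qquad q\in\{2,4\}. \tag{7}
$$

By (3), each $\Delta_\sigma B$ is, up to sign, the indicator of an interval. Condition on $(w,w')$, and list the upward and the downward jumps in $I$ separately, in time order. The process $\sum_\sigma(\theta-\xi_\sigma)(\Delta_\sigma B(c)-\Delta_\sigma B(a))$ is then a difference of two partial-sum processes. Each has at most $A(I)$ independent centered Bernoulli terms.

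A sum of $k$ such terms has $q$-th moment at most $4k^{q/2}\theta(1-\theta)$. Doob's inequality and (6) now give (7), since $(\theta(1-\theta))^{1/q-1}$ is integrable.

A face counted by $A([L,\infty))$ has $T_\sigma>L$ and $w_\sigma\wedge w_\sigma'<T_\sigma$. This has probability at most $2\mathbf E[T;T>L]/n$. Hence
$$
\|\operatorname{osc}_{[L,\infty)}X_n\|_2^2\le C\,\mathbf E[T;T>L]. \tag{8}
$$

*Part (i).* The first bound is Proposition 5. Let $Z=rK(\mu_n,\bar\mu_n)$. Taking $L=0$ in (8) and using (2) gives $\mathbf EZ\le C\sqrt r$.

Put $V=\sum_\sigma\mathbf E[(\Delta_\sigma Z)_+^2\mid w]$. The exponential Efron–Stein inequality [3, Theorem 2] states that, for $\lambda,\eta>0$ with $\lambda\eta<1$,
$$
\log\mathbf Ee^{\lambda(Z-\mathbf EZ)}\le\frac{\lambda\eta}{1-\lambda\eta}\log\mathbf Ee^{\lambda V/\eta}. \tag{9}
$$
We have $|\Delta_\sigma Z|\le\mathbf 1[w_\sigma\wedge w'_\sigma<T_\sigma]$. The faces in $M_n$ therefore contribute at most $r$ to $V$. Each other face contributes at most $T_\sigma/n=(w_\sigma\wedge T_\sigma)/n$. Thus $V\le r+Q(n)$, where
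$$
Q(c)=\frac1n\int_0^c\#\{\sigma:w_\sigma\wedge T_\sigma>y\}\,dy .
$$

The integrand counts the faces whose arrival at time $y$ would decrease $B$. Each of them arrives at rate $1/(n-y)\ge1/n$. Hence $2^{B(c)-r}e^{Q(c)/2}$ is a bounded supermartingale for the filtration generated by $(Y_c)$. It starts at $1$, so $\mathbf Ee^{Q(n)/2}\le2^r$.

Take $\eta=2\lambda$ with $\lambda\le1/2$. The right side of (9) is at most $4\lambda^2(\frac12+\log2)r\le5\lambda^2r$. Markov's inequality with $\lambda=x/10$ proves (i) for $x\le1$. The case $x>1$ is trivial.

*Part (ii).* Let $F=\sum_j\lambda_jX_n(c_j)$ be a finite sum with all $c_j\ne c_*$. Put
$$
\Sigma=\sum_{j,k}\lambda_j\lambda_k\Gamma(c_j,c_k),\qquad S_\theta=\frac12\sum_\sigma\Delta_\sigma F\,\Delta^\xi_\sigma F.
$$
Expand $S_\theta$ by (3). For $a\le b$, we have $n\mathbf E[\epsilon_\sigma(a)\epsilon_\sigma(b)]\to2a$. So Proposition 7 gives
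$$
\frac1{2r}\sum_\sigma\epsilon_\sigma(a)\epsilon_\sigma(b)J_\sigma(a)J^\xi_\sigma(b)\to\frac a{d+1}\Pi_\theta(a,b)\quad\text{in }L^2.
$$
The sum with $J_\sigma(b)J^\xi_\sigma(a)$ has the same law, as one sees by exchanging $w_\sigma$ and $w'_\sigma$ wherever $\xi_\sigma=1$. Thus $S_\theta$ converges in $L^2$ to a constant. By (4), the integral of this constant over $\theta$ is $\Sigma$.

The differences of $F$ are $O(r^{-1/2})$, and they vanish outside a set of faces of expected size $O(r)$. Also,
$$
\Delta_\sigma e^{iyF}=iye^{iyF}\Delta_\sigma F+O(y^2|\Delta_\sigma F|^2).
$$
By (5) and dominated convergence, $\varphi_n(y)=\mathbf Ee^{iyF}$ satisfies
$$
\varphi_n'(y)=-y\int_0^1\mathbf E[e^{iyF}S_\theta]\,d\theta+O(y^2r^{-1/2})=-y\Sigma\,\varphi_n(y)+o(1),
$$
locally uniformly in $y$. Hence $\varphi_n(y)\to e^{-\Sigma y^2/2}$, which proves finite-dimensional convergence. Identity (5) also shows that the covariances converge.

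For tightness, let $I=[a,b]\subset D_\varepsilon\cap[0,L]$. By (3),
$$
A(I)\le\sum_\sigma\Bigl(\mathbf 1[w_\sigma\in I]+\mathbf 1[w'_\sigma\in I]+\mathbf 1[w_\sigma\wedge w'_\sigma\le L]\,(J_\sigma(a)-J_\sigma(b))\Bigr).
$$
Proposition 7 with $\theta=0$, together with (7), gives
$$
\limsup_n\mathbf E(\operatorname{osc}_IX_n)^4\le C\bigl(b-a+L(s(b)-s(a))\bigr)^2. \tag{10}
$$

By (8) and Proposition 6, we can choose $L$ so that the oscillation on $[L,\infty)$ is as small as desired. On $D_\varepsilon\cap[0,L]$, the function $s$ is continuous and monotone. So the sum of the right side of (10) over a partition tends to zero with the mesh.

Thus, for each $\eta>0$, the set $D_\varepsilon$ has a finite partition with $\limsup_n\mathbf P\{\max_I\operatorname{osc}_IX_n>\eta\}<\eta$. This condition and finite-dimensional convergence imply convergence in the supremum norm [27, Theorems 1.5.4 and 1.5.6].

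*Part (iii).* Fubini's theorem gives $\sqrt r(\mu_nf-\bar\mu_nf)=\int X_n\,d\nu$. The Efron–Stein inequality, (3), and Proposition 6 give
$$
\operatorname{Var}X_n(c)\le c\,\mathbf P\{T>c\}\le Ce^{-2\alpha c}.
$$
The variances therefore converge, by dominated convergence. By (ii), the integral over $I_k=D_{1/k}\cap[0,k]$ has the corresponding Gaussian limit. The remaining integral has $L^2$-norm at most $C\int_{I_k^c}e^{-\alpha c}|\nu|(dc)$. This bound is independent of $n$ and tends to zero as $k\to\infty$. ∎

**Proof of Corollary 2.** Take $f(x)=x$, so that $W_n=(r/n)\mu_nf$. Proposition 7 shows that $\Gamma>0$ almost everywhere. ∎

**Proof of Lemma 8.** Differentiating the average of $F(w^\xi)$ over $\xi$ with respect to $\theta$ gives
$$
F(w)-F(w')=\int_0^1\sum_i\mathbf E_\xi\,\Delta_i^\xi F\,d\theta. \tag{11}
$$
Multiply by $G(w)$ and take expectations. Exchanging $w_i$ and $w'_i$ reverses the sign of $\Delta_i^\xi F$, and (5) follows.

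For (6), note that the pair $(w^\xi,w^{1-\xi})$ has the law of $(w,w')$ and is independent of $\xi$. Let $\tilde\Delta_iF$ be $\Delta_iF$ computed for this pair. Then $\tilde\Delta_iF=(1-2\xi_i)\Delta_i^\xi F$. Now $\Delta_i^\xi F$ does not depend on $\xi_i$, and $\mathbf E[(\theta-\xi_i)(1-2\xi_i)]=2\theta(1-\theta)$. Hence
$$
\mathbf E_\xi\,\Delta_i^\xi F=\frac{\mathbf E_\xi[(\theta-\xi_i)\tilde\Delta_iF]}{2\theta(1-\theta)}.
$$
Insert this in (11) and apply the inequalities of Jensen and Minkowski. ∎

The proof of Proposition 5 needs two lemmas. The first is a calculation close to those in [17]. Put
$$
\ell(y)=y^d-\frac{d\,y^{d+1}+1}{d+1},\qquad \Phi(c,y)=e^{-cy^d}+c\,\ell(y).
$$

**Lemma 9.** *We have $\max_{y\in[0,1]}\Phi(c,y)=\mu(c,\infty)$. On $(c_*,\infty)$, the function $t$ is smooth and decreasing, and*
$$
d\,c\,t(c)\,u(c)^{d-1}<1. \tag{12}
$$
*As $c\to\infty$, we have $1-s(c)\le e^{-(1-o(1))c}$.*

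**Proof.** The derivative $\psi'(t)$ has the sign of $k(t)=t-1-d\,t\log t$. This function is strictly concave, with $k(0+)=-1$, $k(1)=0$, and $k'(1)=1-d$. So there is $t_0\in(0,1]$ with $k<0$ on $(0,t_0)$ and $k>0$ on $(t_0,1)$.

The function $R(t)=t-1-\frac{1+dt}{d+1}\log t$ satisfies $R'(t)=k(t)/((d+1)t)$, $R(0+)=\infty$, and $R(1)=0$. Hence $t_*\le t_0$, and $R(t)>0$ exactly when $t<t_*$.

It follows that $t(c)$, for $c>c_*$, is the inverse of $\psi$ on $(0,t_*)$. It is smooth and decreases to zero. The inequality $k(t(c))<0$ is (12). The tail bound follows from $1-s(c)\le(d+1)e^{-cu(c)^d}$.

The derivative $\partial_y\Phi=cd\,y^{d-1}(1-y-e^{-cy^d})$ has the sign of $c-\psi(1-y)$ for $c>0$. So the maximum is attained either at $0$, or at $1-t$ where $t<t_0$ and $\psi(t)=c$. For such $t$, substitution gives $\Phi(c,1-t)-\Phi(c,0)=R(t)$. Therefore $u(c)$ is a maximizer.

The maximum is continuous in $c$ and equals $1$ at $c=0$. For $c\ne c_*$, its derivative is $\partial_c\Phi(c,u(c))=(s(c)-1)/(d+1)$. Hence it equals $\mu(c,\infty)$. ∎

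We now introduce pinning. Let $N=\binom nd$, and let $e_\tau\in\mathbb F^N$ be the basis vector of the $(d-1)$-face $\tau$. For $a,h\ge0$, independently select each $d$-face with probability $1-e^{-a/(n-d)}$ and *pin* each $(d-1)$-face with probability $1-e^{-h}$. Let $U$ be the span of the boundaries of the selected faces and the basis vectors of the pinned faces. Define
$$
\phi(a,h)=\frac{\mathbf E\operatorname{codim}U}N,\qquad \rho(a,h)=\mathbf P\{e_\tau\in U\},\qquad \mathcal E(a,h)=\mathbf P\{\partial\sigma\in U\}-\rho^{d+1}.
$$
These functions are smooth. By symmetry, they do not depend on $\tau$ or $\sigma$. A new generator lowers the codimension exactly when it lies outside $U$. Hence
$$
\partial_h\phi=\rho-1,\qquad \partial_a\phi=\frac{\rho^{d+1}-1+\mathcal E}{d+1},\qquad \phi(0,h)=e^{-h}. \tag{13}
$$

**Lemma 10.** *We have $\mathcal E\ge0$. For $0<\delta\le1\le L$,*
$$
\int_0^L\!\!\int_\delta^L\mathcal E\,dh\,da\le CL^2\bigl(\delta^{1-d}n^{-1}+n^{-1/2}\bigr),
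$$
*where $C$ depends only on $d$.*

**Proof.** Let $\tau_0,\dots,\tau_d$ be the facets of $\sigma$, and let $f_i=\mathbf 1[e_{\tau_i}\in U]$. Write $\mathcal E=\mathcal E_1+\mathcal E_2$, where
$$
\mathcal E_1=\mathbf P\Bigl\{\partial\sigma\in U,\ \prod_if_i=0\Bigr\},\qquad \mathcal E_2=\mathbf E\prod_if_i-\rho^{d+1}.
$$
The $f_i$ are increasing, so Harris's inequality gives $\mathcal E_2\ge0$.

*The term $\mathcal E_1$.* Let $\pi=\mathbf P\{e_{\tau_0}\notin U,\ e_{\tau_0}\in U+\langle e_{\tau_1}\rangle\}$. At least $n-d$ faces $\tau$ meet $\tau_0$ in exactly $d-1$ vertices, and all such pairs are equivalent under vertex permutations. Therefore
$$
\partial_h\rho=\sum_\tau\mathbf P\{e_{\tau_0}\notin U,\ e_{\tau_0}\in U+\langle e_\tau\rangle\}\ge(n-d)\pi .
$$

Suppose $\partial\sigma\in U$ and $e_{\tau_0}\notin U$. Put $U_j=U+\langle e_{\tau_1},\dots,e_{\tau_j}\rangle$. Then $e_{\tau_0}\in U_d$, so $e_{\tau_0}\in U_j\setminus U_{j-1}$ for some $1\le j\le d$. The space $U_{j-1}$ has the law of $U$ conditioned on $\tau_1,\dots,\tau_{j-1}$ being pinned. So the event for this $j$ has probability at most $(1-e^{-h})^{1-j}\pi$. Summing over $j$ and over the choice of $\tau_0$ gives
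$$
\mathcal E_1\le C\delta^{1-d}\,\partial_h\rho/n\qquad(h\ge\delta). \tag{14}
$$

*The term $\mathcal E_2$.* Let $\kappa=\operatorname{Cov}(f_0,f_1)$. We first reduce to $\kappa$ by Newman's argument [24]. The function $\sum_{i<j}f_i-\prod_{i<j}f_i$ is increasing, so Harris's inequality gives $\operatorname{Cov}(\prod_{i<j}f_i,f_j)\le j\kappa$. Telescoping yields $\mathcal E_2\le\binom{d+1}2\kappa$.

Let $\mathcal S$ consist of the $m=n-d+1$ faces of dimension $d-1$ that contain $\tau_0\cap\tau_1$. Put $g=1-f_0$ and $Z=\#\{\tau\in\mathcal S:e_\tau\notin U\}$. By symmetry,
$$
\operatorname{Cov}(g,Z)=\operatorname{Var}g+(m-1)\kappa\ge m\kappa .
$$

Enlarge $U$ to $U(y)$ by pinning each member of $\mathcal S$ afresh with probability $1-e^{-y}$. Let $\mathbf E'$ average over these new pins. For $\eta>0$, set
$$
G=\mathbf E'\dim U(\eta)-\dim U=\int_0^\eta\mathbf E'\,\#\{\tau\in\mathcal S:e_\tau\notin U(y)\}\,dy .
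$$
Then $Z-G/\eta\ge0$. By monotonicity, its mean is at most $m(\rho(a,h+\eta)-\rho(a,h))$. Since $0\le g\le1$, the same quantity bounds $\operatorname{Cov}(g,Z-G/\eta)$.

Adding or removing one generator of $U$ changes $G$ by at most $1$. Apply (5) to the selection and pinning indicators, whose means we write as $p_i=1-e^{-\lambda_i}$. Since $p_i\le\lambda_i$,
$$
\operatorname{Cov}(g,G)\le\sum_i\lambda_i(1-p_i)\,\mathbf P\{i\text{ is pivotal for }g\}=a\,\partial_a\rho+h\,\partial_h\rho .
$$
Combining these estimates gives
$$
\kappa\le\frac{a\,\partial_a\rho+h\,\partial_h\rho}{m\eta}+\rho(a,h+\eta)-\rho(a,h). \tag{15}
$$

The function $\rho$ takes values in $[0,1]$ and increases in both variables. So (14) integrates to at most $CL\delta^{1-d}/n$, and (15) integrates to at most $2L^2/(m\eta)+L\eta$. Take $\eta=n^{-1/2}$. ∎

**Proof of Proposition 5.** Along a path with $h'(a)=-y(a)^d$ and $y(a)\in[0,1]$, equation (13) gives
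$$
\frac d{da}\phi(a,h(a))=\ell(y)+\Bigl[\frac{\rho^{d+1}+d\,y^{d+1}}{d+1}-\rho y^d\Bigr]+\frac{\mathcal E}{d+1}. \tag{16}
$$
The bracket is nonnegative by the AM–GM inequality, and it vanishes when $y=\rho$.

First take $y$ constant and $h(a)=(c-a)y^d$. Integrating (16) gives $\phi(c,0)\ge\Phi(c,y)$. By Lemma 9, $\phi(c,0)\ge\mu(c,\infty)$.

For the opposite bound, let $z\in[\delta,2\delta]$ with $\delta\le1$. Solve
$$
h_z'(a)=-\rho(a,h_z(a))^d,\qquad h_z(c)=z,
$$
backward on $[0,c]$. The solution stays in $[\delta,c+2]$, and
$$
\partial_zh_z(a)=\exp\int_a^c\partial_h(\rho^d)(x,h_z(x))\,dx\ge1. \tag{17}
$$
Define $\bar y\in[0,1]$ by $c\bar y^d=\int_0^c\rho^d\,da$, where $\rho$ is evaluated along this path. Then $h_z(0)=z+c\bar y^d$. Jensen's inequality gives $\int_0^c\rho^{d+1}da\ge c\bar y^{d+1}$, so $\int_0^c\ell(\rho)\,da\le c\,\ell(\bar y)$. Using $|\partial_h\phi|\le1$ and (16), we obtain
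$$
\phi(c,0)\le z+\phi(c,z)\le2\delta+\Phi(c,\bar y)+\int_0^c\mathcal E(a,h_z(a))\,da .
$$

Average over $z\in[\delta,2\delta]$, change variables using (17), and apply Lemmas 9 and 10. This gives
$$
0\le\phi(c,0)-\mu(c,\infty)\le2\delta+C(c+2)^2\bigl(\delta^{-d}n^{-1}+\delta^{-1}n^{-1/2}\bigr).
$$
With $\delta=n^{-\gamma}$, the right side is at most $C(c+2)^2n^{-\gamma}$.

It remains to return to $Y_c$. For $c\le\log n$, put $c'=-(n-d)\log(1-c/n)=c+O(n^{-1}\log^2n)$. Since $r/N=1-d/n$,
$$
\phi(c',0)=\frac dn+\Bigl(1-\frac dn\Bigr)\bar\mu_n(c,\infty).
$$
As $\mu$ has a bounded density, the claim follows for $c\le\log n$. For larger $c$, use the monotonicity of both tails and the bound $\mu(\log n,\infty)\le Cn^{-1/2}$. ∎

**Proof of Proposition 6.** By (2), the function $\bar\mu_n(c,\infty)$ is convex, with derivative $-\mathbf P\{T>c\}/(d+1)$. Derivatives of convergent convex functions converge wherever the limit is differentiable. This proves the first claim.

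For the second, we amplify as in [12]. The union of $k$ independent copies of $Y_c$ is stochastically contained in $Y_{kc}$. Hence $\mathbf P\{T>kc\}\le\mathbf P\{T>c\}^k$. By Lemma 9 and the first claim, some fixed $c>0$ satisfies $\mathbf P\{T>c\}\le e^{-\alpha c}$ for all large $n$. The finitely many other $n$ are absorbed into $C_\alpha$, because $T\le n$. ∎

To prove Proposition 7, we approximate $J_\sigma(c)$ by a local variable $J^{(k)}_\sigma(c)$ that does not involve the field. For $c<c_*$, set $J^{(k)}_\sigma(c)=1$.

For $c>c_*$, define $\{0,1\}$-valued messages on pairs $(\tau,\sigma')$, where $\sigma'\in Y_c\cup\{\sigma\}$ and $\tau$ is a facet of $\sigma'$. Let $m_0\equiv1$. Let $m_{k+1}(\tau,\sigma')=1$ if and only if $\tau$ lies in another face $\sigma''\in Y_c\cup\{\sigma\}$ whose remaining $d$ facets $\tau'$ all have $m_k(\tau',\sigma'')=1$. The messages decrease in $k$. Set
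$$
J^{(k)}_\sigma(c)=1-\prod_{\tau\text{ a facet of }\sigma}m_k(\tau,\sigma).
$$

We use the standard local tree approximation [17]. Let $Y^+=\{\sigma:w_\sigma\wedge w'_\sigma\le L\}$. Start from finitely many fixed $(d-1)$-faces. Reveal the faces of $Y^+$ containing them, then those containing the new facets, and continue for $k$ generations.

This exploration is dominated by a branching process with offspring $d\cdot\mathrm{Bin}(n,2L/n)$, so its size has bounded moments. With probability $1-o(1)$, every revealed face brings a new vertex. The explorations therefore converge to independent trees, in which each $(d-1)$-face has a Poisson number of child $d$-faces.

**Lemma 11.** *For $c\ne c_*$, $\ \lim_{k\to\infty}\lim_{n\to\infty}\mathbf P\{J_\sigma(c)\ne J^{(k)}_\sigma(c)\}=0$.*

**Proof.** For $c<c_*$, this follows from Proposition 6. Let $c>c_*$. If $J_\sigma(c)=0$, then $\sigma$ lies in the support of a cycle in $Y_c\cup\{\sigma\}$. Every facet of a face in this support lies in a second such face. By induction, all messages within the support equal $1$. Thus $J^{(k)}_\sigma(c)\le J_\sigma(c)$.

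The tree approximation gives $\mathbf EJ_\sigma^{(k)}(c)\to1-u_k(c)^{d+1}$, where $u_0=1$ and $u_{k+1}=1-e^{-cu_k^d}$. This sequence decreases to the largest fixed point, which is $u(c)$. Since $\mathbf EJ_\sigma(c)\to1-u(c)^{d+1}$, the lemma follows. ∎

**Proof of Proposition 7.** Replace each $J$ by its local version $J^{(k)}$. Both are independent of $\chi_\sigma$, and $\mathbf E|\chi_\sigma|\le2L/n$. By Lemma 11, the $L^1$ error vanishes as $n\to\infty$ and then $k\to\infty$.

Fix $k$, and resample $(w_\sigma,w_\sigma',\xi_\sigma)$ at one face. Nothing changes unless this face lies in $Y^+$ before or after, which has probability at most $4L/n$. In that case, only summands within $k$ generations of $\sigma$ can change. Their number has bounded second moment and is independent of the resampled variables. By Efron–Stein, the normalized sum has variance $O(1/r)$.

All the normalized sums are bounded by $|Y^+|/r$, which is bounded in $L^4$. It therefore suffices to find the limiting mean.

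If $a<c_*$, we get $\Pi_\theta(a,b)=1-s(b)$, and all the claims follow. Let $a>c_*$, and put $x=(1-\theta)a$. In the limiting tree, child faces in both $Y_a$ and $Y^\xi_b$ occur with Poisson mean $x$. Those in only the first, or only the second, occur with means $a-x$ and $b-x$.

Let $z_k$ be the probability that a facet sends message $m_k=1$ in both complexes. Computing the probability that it sends $0$ in both gives
$$
1-u_{k+1}(a)-u_{k+1}(b)+z_{k+1}=\exp\bigl(-a\,u_k(a)^d-b\,u_k(b)^d+xz_k^d\bigr).
$$
So $z_k$ decreases to a solution $z\in[0,u(a)]$ of
$$
1-u(a)-u(b)+z=t(a)\,t(b)\,e^{xz^d}. \tag{18}
$$
The $d+1$ facets have independent trees, so
$$
\Pi_\theta(a,b)=1-s(a)-s(b)+z^{d+1}.
$$
Equation (18) gives $z\ge u(a)u(b)$, which proves the lower bound on $\Pi_\theta$.

For $x\le a$ and $z\le u(a)$, we have $e^{xz^d}\le1/t(a)$. So the $z$-derivative of the right side of (18) is at most $d\,a\,u(a)^{d-1}t(b)$. This is less than $1$, by (12) and $t(b)\le t(a)$. Hence the solution $z=z(x)$ is unique and smooth. Substitution shows that $z(0)=u(a)u(b)$ and $z(a)=u(a)$. In particular, $\Pi_0(a,a)=1-s(a)$.

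Finally, let $y$ denote the left side of (18). It runs from $t(a)t(b)$ to $t(b)$, and $xz^d=\log\bigl(y/(t(a)t(b))\bigr)$. Integration by parts gives
$$
\begin{aligned}
\int_0^az^{d+1}dx&=a\,s(a)-(d+1)\int_{t(a)t(b)}^{t(b)}\log\frac y{t(a)t(b)}\,dy\\
&=a\,s(a)+(d+1)\,t(b)\bigl(1-t(a)+\log t(a)\bigr).
\end{aligned}
$$
Adding $a(1-s(a)-s(b))$ and dividing by $d+1$ proves (4). ∎

## 4 Extensions

We give two extensions. The first allows the field to be chosen after the weights are seen. The second concerns integral homology. Superscripts now indicate the field, of which only the characteristic matters.

### 4.1 All fields at once

Let $M_n^\cap=\bigcap_{\mathbb F}M_n^{\mathbb F}$ and $T^\cap_\sigma=\min_{\mathbb F}T^{\mathbb F}_\sigma$.

**Corollary 12.** *We have $\mathbf E|M_n^\cap|/r\to1$. Consequently, $\sup_{\mathbb F}K(\mu_n^{\mathbb F},\mu)\to0$ in every $L^q$, $q<\infty$. Also, $\mathbf P\{T_\sigma^\cap\le c\}\to0$ for $c<c_*$.*

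**Proof.** Fix a prime $p$. The variables $J^{(k)}_\sigma$ do not depend on the field. So Lemma 11, Proposition 6, and dominated convergence give
$$
\mathbf E|T_\sigma^{\mathbb Q}-T_\sigma^{\mathbb F_p}|=\int_0^\infty\mathbf P\{J_\sigma^{\mathbb Q}(c)\ne J_\sigma^{\mathbb F_p}(c)\}\,dc\to0 .
$$
Hence $\mathbf E|M_n^{\mathbb Q}\setminus M_n^{\mathbb F_p}|=o(r)$.

We handle large primes with a determinant bound, as in [12, 15, 19]. List $M_n^{\mathbb Q}$ as $\sigma_1,\dots,\sigma_r$ by increasing weight. Let $\Lambda_j$ be the lattice of integer points in the rational span of $\partial\sigma_1,\dots,\partial\sigma_j$. In $\Lambda_j/\Lambda_{j-1}\cong\mathbb Z$, the vector $\partial\sigma_j$ is $g_j$ times a generator, for some integer $g_j\ge1$.

The Gram determinant of the $\partial\sigma_j$ is $(\prod_jg_j)^2$ times that of a basis of $\Lambda_r$. The latter is a positive integer. By Hadamard's inequality, $\prod_jg_j\le(d+1)^{r/2}$.

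Suppose $\sigma_j\notin M_n^{\mathbb F_p}$. Then $\partial\sigma_j=y+pz$, where $y$ is an integer combination of boundaries of lighter faces and $z$ is an integer vector. So $y\in\Lambda_{j-1}$ and $z\in\Lambda_j$, whence $p\mid g_j$. For each $P\ge2$, it follows that
$$
|M_n^{\mathbb Q}\setminus M_n^\cap|\le\sum_{p\le P}|M_n^{\mathbb Q}\setminus M_n^{\mathbb F_p}|+\frac{r\log(d+1)}{2\log P}.
$$
Letting $n\to\infty$ and then $P\to\infty$ proves the first claim. The second follows from $K(\mu_n^{\mathbb F},\mu_n^{\mathbb Q})\le1-|M_n^\cap|/r$.

As in (2), we have $\mathbf E|M_n^{\mathbb Q}\setminus M_n^\cap|=\frac r{d+1}\mathbf E(T_\sigma^{\mathbb Q}-T_\sigma^\cap)$. Thus $T_\sigma^{\mathbb Q}-T_\sigma^\cap\to0$ in $L^1$, and Proposition 6 gives the last claim. ∎

### 4.2 Acyclicity and torsion in $Y(n,c/n)$

A *core* is a nonempty set of $d$-faces in which no $(d-1)$-face lies in exactly one member. We use the following result [1, Theorem 4.1]. For $d\ge2$ and $c>0$, there is $\delta>0$ such that, with high probability, every minimal core in $Y(n,c/n)$ with at most $\delta n^d$ faces contains the boundary of a $(d+1)$-simplex. Linial and Peled [17] used it for the same purpose over $\mathbb R$.

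**Corollary 13.** *Fix $d\ge2$ and $c>0$.*

*(i) If $c<c_*$, then with high probability $H_d(Y_c;\mathbb F)$ is generated by boundaries of $(d+1)$-simplices, for all fields $\mathbb F$ at once. In particular, $H_{d-1}(Y_c;\mathbb Z)$ is torsion-free with high probability.*

*(ii) If $c>c_*$, then $\liminf_n\mathbf P\{H_{d-1}(Y_c;\mathbb Z)\text{ has an element of order }2\}>0$.*

Since $\beta_d=|Y_c|-r+B(c)$, Theorem 1 also shows that $\beta_d(Y_c;\mathbb F)$ has order $n^d$ for $c>c_*$. So $c_*$ is the acyclicity threshold over every field. Part (i) proves the Łuczak–Peled conjecture for fixed $c<c_*$, and part (ii) disproves it for fixed $c>c_*$.

**Proof.** By the universal coefficient theorem, $H_{d-1}(Y_c;\mathbb Z)$ has no $p$-torsion if and only if every $d$-cycle modulo $p$ is the reduction of an integer cycle.

(i) Over any field, the cycles of minimal support generate $H_d$, and their supports are cores. On the event just quoted, such a support either is the boundary of a simplex or has more than $\delta n^d$ faces. Each face in the support has $w_\sigma\le c$ and $T^\cap_\sigma\le c$. By Corollary 12, the expected number of faces with these two properties is
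$$
\frac{rc}{d+1}\,\mathbf P\{T^\cap_\sigma\le c\}=o(n^d).
$$
Markov's inequality excludes the large supports for all fields at once.

(ii) We use Möbius strips on five vertices. Mészáros [20] used the related cocycles supported on $5$-cycles to study $2$-torsion in determinantal hypertrees.

Take a set $\omega$ of $d-2$ vertices and five further vertices $v_i$, $i\in\mathbb Z/5$. The corresponding *strip* $S$ consists of the five faces $[\omega,v_i,v_{i+1},v_{i+2}]$. Its *inner facets* are the five sets $\omega\cup\{v_i,v_{i+1}\}$. Call $S$ *good* if:

- $S\subset Y_c$;
- no face of $Y_c\setminus S$ contains an inner facet;
- the mod $2$ boundary of $S$ is a mod $2$ boundary in $Y_c\setminus S$.

A good strip lies in the support of a mod $2$ cycle. For an integer cycle, the inner facets force its coefficients $z_i$ on $S$ to satisfy $z_i+z_{i+1}=0$. Since $5$ is odd, they all vanish. So a good strip forces $2$-torsion.

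Fix $S$. Let $S'$ be the cone over its mod $2$ boundary, with apex a fixed outside vertex. Then $S'$ and $S$ have the same mod $2$ boundary. The faces of $S'$ have $j=j(d)$ distinct facets in total, none of which is an inner facet.

Consider the event that no face of $Y_c$ contains an inner facet and that $J^{\mathbb F_2}_\sigma(c)=0$ for all $\sigma\in S'$. By Lemma 11 and the tree approximation, its probability tends to $e^{-5c}u(c)^j>0$. Given $S\subset Y_c$, the law of $Y_c\setminus S$ is within $O(1/n)$ of the unconditional law of $Y_c$ in total variation. So $S$ is good with probability of order $n^{-5}$. There are $\Theta(n^{d+3})$ strips, and the number $Z$ of good ones has mean $\Theta(n^{d-2})$.

Two strips with the same $\omega$ that share $i$ faces share at least $i$ vertices outside $\omega$. So, for each $\omega$, the number of strips contained in $Y_c$ has bounded second moment. Minkowski's inequality gives $\|Z\|_2=O(n^{d-2})$. Hence $\mathbf P\{Z>0\}\ge(\mathbf EZ)^2/\mathbf EZ^2$ is bounded away from zero. ∎

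## 5 Summary and Future Directions

The limiting distribution of the MSA weights and their Gaussian fluctuations are the same over all fields. Three questions remain open.

1. *The optimal rate.* We do not claim that $\gamma$ is sharp. Our bound on $\bar\mu_n-\mu$ exceeds the scale $r^{-1/2}$, so the central limit theorems are centered at $\bar\mu_n$ rather than at $\mu$.
2. *The critical window.* Theorem 1(i) bounds the fluctuations at $c_*$, but we do not identify their law.
3. *Supercritical torsion.* For $c>c_*$, does all torsion come from bounded configurations such as the strips above?
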